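\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\DeclareMathOperator{\Div}{div}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title{Unconditional scaling laws and a logarithmic zeroth law for the\\ 3D Navier-Stokes equations with Ornstein-Uhlenbeck forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Existing derivations of the 4/5 law for stationary solutions of the randomly forced Navier-Stokes equations assume a bound on the solutions in the vanishing viscosity limit. We prove such a bound for a class of Ornstein-Uhlenbeck forces on $\T^3$ which excite finitely many Fourier modes and do not depend on the viscosity $\nu$. For each of these forces and every $\nu$ there is a smooth stationary solution, independent of one coordinate. As $\nu\to0$ its mean dissipation converges to a positive number, while its mean energy is of order $\log(1/\nu)$. Thus the zeroth law of turbulence holds up to a logarithm, and the 4/3 and 4/5 laws hold with a nonzero flux for $\sqrt{\nu\log(1/\nu)}\ll\ell\ll1$. We also give a fixed smooth Gaussian force in a no-slip channel for which the local 4/3 and 4/5 laws hold, with a limiting dissipation that is positive at every interior point.
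\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Statement of the main results}
We study statistically stationary solutions of
\begin{equation}\tag{NSE}\label{NSE}
\begin{cases}\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+Z_t,\qquad \Div u=0,\\
dZ_t=-LZ_t\,dt+dW_t,\end{cases}
\end{equation}
the system for which Papathanasiou \cite{Pap} derived conditional local scaling laws. The domain $D$ is the torus $\T^3=(\R/2\pi\mathbb Z)^3$, where all fields have mean zero, except in Theorem \ref{T3}. Lebesgue measure is normalized to have mass one, $\|\cdot\|$ is the $L^2$ norm, $\Pi_N$ is the projection on wavenumbers of length at most $N$, and $\nu\in(0,1]$. We write $T_hu(x)=u(x+h)$ and $\delta_hu=T_hu-u$.

\begin{definition}[\cite{BCPW,Pap}]
For a stationary solution $u$ and $\psi\in C_c^\infty(D)$, let
$$S_0(\ell)=\E\fint_{S^2}\int\psi\,|\delta_{\ell n}u|^2\,\delta_{\ell n}u\cdot n\,dx\,dS(n),\qquad
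S_\parallel(\ell)=\E\fint_{S^2}\int\psi\,(\delta_{\ell n}u\cdot n)^3dx\,dS(n).$$
A family $u^\nu$ of stationary solutions has \emph{weak anomalous dissipation} if
\begin{equation}\tag{WAD}\label{WAD}\lim_{\nu\to0}\nu\E\|u^\nu\|^2=0.\end{equation}
\end{definition}

Our assumptions concern the force alone. Let $\mathcal E$ be the span of finitely many eigenfunctions of the Stokes operator $A$. We take $L=A$ on $\mathcal E^\perp$, and we let $L$ be any operator on $\mathcal E$ with positive definite symmetric part. The noise is $W=B\beta$, where $B:\R^d\to\mathcal E$ is linear and $\beta$ is a two-sided Brownian motion. None of these objects depends on $\nu$. The stationary force, its transfer function and its spectral density are
$$Z_t=\int_{-\infty}^te^{-(t-s)L}B\,d\beta_s,\qquad G(s)=(s+L)^{-1}B,\qquad \Sigma(\omega)=G(i\omega)G(i\omega)^*.$$
Fix an eigenvalue $\lambda>0$ of $-\Delta$ on $\T^2$ and set
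$$\V=\{w:\T^2\to\R^2\ :\ \Div w=0,\ -\Delta w=\lambda w\}.$$

\begin{assumption}\label{a1}
$\mathcal E$ consists of the fields $(w(x_1,x_2),g(x_1,x_2))$ with $w\in\V$ and $g$ in a finite dimensional space $\mathcal E_3$ of trigonometric polynomials of mean zero.
\end{assumption}
We split $Z=(F,f)$ and $G=(G_h,G_3)$ into horizontal and vertical parts, and we denote the spectral density of $F$ by $\Sigma_h$.
\begin{assumption}\label{a2}
$\Sigma_h(\omega)$ is invertible for some $\omega$, and $\Sigma(\omega)$ has rank larger than $\dim\V$ for some $\omega$.
\end{assumption}
\begin{assumption}\label{a3}
$\Sigma_h(0)=0$.
\end{assumption}
Assumption \ref{a2} says that all of $\V$ is forced and that $f$ is not determined by $F$. Assumption \ref{a3} says that $F$ has no power at zero temporal frequency.

Here is an example with $\lambda=1$. Let $g_1,\dots,g_6$ be $\sin x_2$, $\cos x_2$, $\sin x_1$, $\cos x_1$, $\sin(x_1+x_2)$, $\cos(x_1+x_2)$, and put
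\begin{gather}
Z=\Big(X_1g_1+X_2g_2,\ X_3g_3+X_4g_4,\ \sum_{j=1}^6Y_jg_j\Big),\label{ex}\\
dY_j=-Y_j\,dt+d\beta_j,\qquad dX_j=-(X_j+Y_j)\,dt+d\beta_j.\label{XY}
\end{gather}
The transfer functions of $Y_j$ and $X_j$ are $1/(1+s)$ and $s/(1+s)^2$, so the three assumptions hold. The noise acts along six orthogonal Stokes eigenfunctions, as required in \cite{Pap}, and the law of $Z$ is translation invariant.

Under Assumption \ref{a1} there is a smooth stationary solution $u^\nu$ of \eqref{NSE}, adapted to the noise and independent of $x_3$. It is given by \eqref{sol} below. If $\lambda=1$, it is the only $x_3$-independent stationary martingale solution, up to equality in law (Appendix \ref{App}).

\begin{thm}\label{T1}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. Then $u^\nu$ satisfies \eqref{WAD} if and only if Assumption \ref{a3} holds. In that case there are constants $\ep,c,C,N_0>0$, depending only on the force, such that
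\begin{gather}
\lim_{\nu\to0}\nu\E\|\nabla u^\nu\|^2=\lim_{\nu\to0}\E\langle u^\nu,Z\rangle=\ep,\label{diss}\\
c\log N\le\E\|\Pi_Nu^\nu\|^2\le C\log N\qquad\text{for }N_0\le N\le\nu^{-1/2},\label{spec}\\
c\log(1/\nu)\le\E\|u^\nu\|^2\le C\log(1/\nu)\qquad\text{for }\nu\le N_0^{-2}.\label{en}
\end{gather}
\end{thm}

\begin{thm}\label{T2}
Suppose that Assumptions \ref{a1}--\ref{a3} hold. Let $\psi\equiv1$ or, if the law of $Z$ is translation invariant, let $\psi$ be any smooth function. Then for all $\nu\le1/2$ and $0<\ell\le1$,
$$\left|\frac{S_0(\ell)}{\ell}+\frac43\nu\E\int\psi|\nabla u^\nu|^2dx\right|
+\left|\frac{S_\parallel(\ell)}{\ell}+\frac45\nu\E\int\psi|\nabla u^\nu|^2dx\right|
\le C_\psi\left(\ell^2+\frac{\sqrt{\nu\log(1/\nu)}}{\ell}\right),$$
and $\nu\E\int\psi|\nabla u^\nu|^2dx\to\ep\int\psi\,dx$ as $\nu\to0$.
\end{thm}

Our last theorem concerns the channel $D=\T\times(0,\pi)\times\T$, with $u=0$ on the walls. With $X_j,Y_j$ as in \eqref{XY}, we take the force
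\begin{equation}\label{exch}
Z=\sin x_2\,\big(X_3,\ 0,\ Y_1\sin x_1+Y_2\cos x_1\big).
\end{equation}
It is a linear image of the Ornstein-Uhlenbeck process $(X_3,Y_1,Y_2,Y_3)$.

\begin{thm}\label{T3}
The Navier-Stokes equations in the no-slip channel with the force \eqref{exch} have smooth adapted stationary solutions $u^\nu$ which satisfy \eqref{WAD}. There are a smooth function $\ep(x_2)$, positive on $(0,\pi)$, and scales $\ell_\nu\to0$ such that for every $\psi\in C_c^\infty(D)$,
$$\lim_{\nu\to0}\nu\E\int\psi|\nabla u^\nu|^2dx=\int\psi\,\ep\,dx,$$
$$\lim_{\ell_I\to0}\limsup_{\nu\to0}\sup_{\ell\in[\ell_\nu,\ell_I]}
\left(\left|\frac{S_0(\ell)}{\ell}+\frac43\int\psi\,\ep\,dx\right|+\left|\frac{S_\parallel(\ell)}{\ell}+\frac45\int\psi\,\ep\,dx\right|\right)=0.$$
\end{thm}

\subsection{Discussion and context}
Kolmogorov's theory \cite{K41,Frisch} describes a statistically steady flow stirred at large scales by a mechanism that does not depend on $\nu$. Its basic postulate, the zeroth law, is that the ratio $\nu\E\|\nabla u\|^2/(\E\|u\|^2)^{3/2}$ stays bounded below as $\nu\to0$. In Theorem \ref{T1} this ratio is of order $(\log(1/\nu))^{-3/2}$, and the energy in any fixed range of scales is bounded uniformly in $\nu$. The effect is nonlinear: since $G(0)=L^{-1}B\ne0$, the Stokes equations with the same force have energy of order $1/\nu$. Recent simulations suggest that the ratio may decay slowly in fully developed periodic turbulence as well \cite{IDES}, although we do not claim that the mechanism is the same.

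Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} showed that \eqref{WAD} implies the 4/5 law for white-in-time forcing on $\T^3$. Papathanasiou \cite{Pap} obtained local laws for \eqref{NSE} from precompactness in $L^3$ and bounds on the pressure. He also pointed out that for a time-correlated force one needs to know, in addition, that the energy input does not vanish in the limit. The existence of stationary solutions with weak anomalous dissipation is listed as open in \cite{HPZZ} and more recently in \cite{LLW}. As far as we know, Theorem \ref{T1} gives the first such family with nonvanishing input for a smooth random force that is independent of the viscosity.

There are by now many deterministic examples of anomalous dissipation, beginning with that of Bru\`e and De Lellis \cite{BDL}; see \cite{BCCDS,JS,CP}. Cheskidov \cite{Che} obtained one for long-time averages. Hofmanov\'a, Pappalettera, Zhu and Zhu \cite{HPZZ} proved a time-integrated 4/5 law for the solutions of \cite{BCCDS}; see also \cite{Nov}. These examples have bounded energy. However, their forces are built from the desired solution, depend on $\nu$, and act on scales that tend to zero with $\nu$. In contrast, \eqref{ex} is a single Gaussian Markov process supported on $|k|\le\sqrt2$, and it works for all viscosities.

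Like those works and \cite{JY}, we use $x_3$-independent flows $u=(v,\theta)$, in which $\theta$ is a passive scalar. The bounds \eqref{spec} are then a cumulative form of Batchelor's $k^{-1}$ law. Bedrossian, Blumenthal and Punshon-Smith proved Yaglom's law, mixing uniformly in the diffusivity, and Batchelor's law for scalars carried by a random flow at a \emph{fixed} Reynolds number \cite{BBP1,BBP2,BBP3}. Our passage from mixing to the spectrum follows their idea; see also \cite{LM}.

Their theorems do not apply here. Our flow $v$ depends on the parameter $\nu$ that is sent to zero, it has a relaxation time $1/\nu$, and it is correlated with the source of $\theta$. We prove the mixing estimate directly, by showing that the covariance of the scalar contracts in the Hilbert-Schmidt norm. The argument borrows Bekka's use of almost invariant Hilbert-Schmidt operators \cite{Bek}, and the use of two transverse shears familiar from expander graphs \cite{GG}. Other operator-theoretic approaches to mixing by random maps appear in \cite{BFP,DD}. The proof of \eqref{WAD} in the channel is in the spirit of \cite{BCG}.

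Our estimates also identify the inviscid limit, which gives an unconditional counterpart of \cite[Proposition 1]{Pap} in a weaker topology.

\begin{prop}\label{IL}
Under Assumptions \ref{a1}--\ref{a3}, $u^\nu(t)$ converges as $\nu\to0$ in $L^2(\Omega;H^{-\sigma})$ for every $\sigma>0$. The limit $u^0=(v^0,\theta^0)$ is stationary and adapted, $v^0$ is smooth in $x$, and $\E\langle u^0,Z\rangle=\ep$. It solves the forced Euler equations in the form
$$\partial_tv^0+v^0\cdot\nabla v^0+\nabla p^0=F,\qquad\partial_t\theta^0+\Div(v^0\theta^0)=f.$$
\end{prop}

We end with what is not proved. The exact zeroth law is not obtained. By \eqref{en} the logarithm cannot be removed for our solutions on $\T^3$, so they obey the conclusions of \cite{Pap} while violating its precompactness assumption. In the channel we prove only \eqref{WAD}, with no logarithmic bound. Our forces are degenerate, and we say nothing about solutions that depend on $x_3$. Finally, Assumption \ref{a3} requires correlations in time, so the question for purely white-in-time forcing remains open.

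\section{Preliminary results}
Unless stated otherwise, constants do not depend on $\nu$.

If $w=\nabla^\perp\phi\in\V$ with $-\Delta\phi=\lambda\phi$, then $w\cdot\nabla w=\frac12\nabla(|w|^2+\lambda\phi^2)$ is a gradient. Hence $u=(v,\theta)$ with $v(t)\in\V$ solves \eqref{NSE} as soon as
$$\partial_tv=-\nu\lambda v+F,\qquad\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta+f.$$
Let $U^\nu_{s,t}$ be the solution operator, from time $s$ to time $t$, of the second equation with $f=0$. On the space $L_0^2$ of mean zero functions it has norm at most $e^{-\nu(t-s)}$. We define $u^\nu=(v^\nu,\theta^\nu)$ by
\begin{equation}\label{sol}
v^\nu_t=\int_{-\infty}^te^{-\nu\lambda(t-s)}F_s\,ds,\qquad\theta^\nu_t=\int_{-\infty}^tU^\nu_{s,t}f_s\,ds,
\end{equation}
and often omit the index $\nu$. This process is stationary and adapted, and it is smooth in $x$ by parabolic regularity. All moments of $\|\theta\|$ are finite, and the energy identity gives
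\begin{equation}\label{bal}
\nu\E\|\nabla\theta\|^2=\E\langle\theta,f\rangle,\qquad\nu\E\|\nabla v\|^2=\E\langle v,F\rangle.
\end{equation}
Since $\|\theta\|_{L^3}^3\le C\|\theta\|^2\|\nabla\theta\|$, the structure functions are well defined. The same formulas define the solutions of Theorem \ref{T3}. In that case $\lambda=1$, $v=(a^\nu(t)\sin x_2,0)$, and $U^\nu$ carries Dirichlet conditions.

\begin{lemma}\label{Lv}
Under Assumptions \ref{a1} and \ref{a3} there is a stationary Gaussian process $v^0$ such that $\E\|v^\nu_t-v^0_t\|^2\to0$ as $\nu\to0$. Moreover $\E\|v^\nu_t\|^2\le C$, and for some $c>0$,
\begin{equation}\label{expm}
\E\exp\big(c\|v^\nu\|^2_{H^1(0,n;\V)}\big)\le e^{Cn},\qquad n\ge1.
\end{equation}
\end{lemma}
\begin{proof}
Since $G_h(0)=0$, we have $G_h(s)=sK(s)$ with $K$ rational and without poles in $\operatorname{Re}s\ge0$. Let $v^0$ be the process with transfer function $K$. The transfer functions of $v^\nu$ and $\partial_tv^\nu$ are
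$$\frac{s}{s+\nu\lambda}K(s)\qquad\text{and}\qquad\frac{s}{s+\nu\lambda}G_h(s).$$
At $s=i\omega$ both are bounded by $C(1+\omega^2)^{-1/2}$. This gives the second moment bound and, by dominated convergence, the limit. It also shows that the covariance of $(v^\nu,\partial_tv^\nu)$ on $L^2(0,n)$ has eigenvalues $\mu_i\le C$ with $\sum\mu_i\le Cn$. The left side of \eqref{expm} equals $\prod(1-2c\mu_i)^{-1/2}$, which is at most $\exp(2c\sum\mu_i)$ for small $c$.
\end{proof}

Let $U^0_{s,t}$ denote transport by $v^0$. For smooth $g$, Duhamel's formula gives
\begin{equation}\label{conv}
\|U^\nu_{s,t}g-U^0_{s,t}g\|\le\int_s^t\Big(\nu\|\Delta U^0_{s,r}g\|+\|v^\nu_r-v^0_r\|_{L^\infty}\|\nabla U^0_{s,r}g\|\Big)dr\longrightarrow0
\end{equation}
in probability as $\nu\to0$. The left side is also bounded by $2\|g\|$. Lemma \ref{Lv} and \eqref{conv} hold in the channel too, with $K(s)=(1+s)^{-2}$ and $g$ vanishing on the walls.

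Although $v$ has a long memory, it can be altered on a unit time interval without affecting anything outside that interval. By the \emph{response} to $y\in C_c^\infty((0,1);\R^d)$ we mean the deterministic change in $(Z,v)$ caused by replacing $d\beta$ with $d\beta+y\,dt$.

\begin{lemma}\label{Lresp}
Under Assumptions \ref{a1} and \ref{a2} there are a real polynomial $\mathsf r\ne0$ and a polynomial $\mathsf q\neq0$ with coefficients in $\mathcal E_3$, both independent of $\nu$, with the following properties.
\begin{enumerate}
\item[(i)] For each $\eta\in C_c^\infty((0,1);\V)$ there is $y$ whose response is supported in $(0,1)$ and changes $v$ by $\mathsf r(\partial_t)\eta$. The $C^1$ norms of $y$ and of its response are at most $C\|\eta\|_{C^m}$, for a fixed $m$.
\item[(ii)] For each $\eta\in C_c^\infty(0,1)$ there is $y$, linear in $\eta$ and independent of $\nu$, whose response leaves $v$ unchanged and changes $f$ by $\mathsf q(\partial_t)\eta$.
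\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathsf p(s)=\det(s+L|_{\mathcal E})$, so that $\mathsf G=\mathsf pG$ is a polynomial matrix. If $y=\mathsf p(\partial_t)\zeta$ with $\zeta\in C_c^\infty((0,1);\R^d)$, then $z=\mathsf G(\partial_t)\zeta$ solves $\dot z+Lz=By$. Thus $z$ is the change in $Z$.

By Assumption \ref{a2}, $\mathsf G_h$ is onto over the field $\R(s)$. Clearing denominators, we find a polynomial matrix $\mathsf M$ with $\mathsf G_h\mathsf M=\mathsf r\,\mathrm{Id}$ and $\mathsf r\ne0$. Take $\zeta=(\partial_t+\nu\lambda)\mathsf M(\partial_t)\eta$. Then $F$ changes by $(\partial_t+\nu\lambda)\mathsf r(\partial_t)\eta$, so $v$ changes by $\mathsf r(\partial_t)\eta$. This proves (i).

Since $\mathsf G$ has larger rank than $\mathsf G_h$, there is a polynomial vector $\mathsf m$ with $\mathsf G_h\mathsf m=0$ and $\mathsf q:=\mathsf G_3\mathsf m\ne0$. Taking $\zeta=\mathsf m(\partial_t)\eta$ proves (ii).
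\end{proof}

The next lemma is the form that the von K\'arm\'an-Howarth-Monin argument of \cite{BCPW,Pap} takes for our flows.

\begin{lemma}\label{KHM}
Let $\psi\equiv1$ on the torus, or $\psi=\psi(x_2)\in C_c^\infty(0,\pi)$ in the channel. For $h\in\R^2$ put
$$I(h)=\frac12\E\int\psi\,(f\,T_h\theta+\theta\,T_hf)\,dx.$$
If $\ell\le1$ and, in the channel, $\ell<\operatorname{dist}(\operatorname{supp}\psi,\partial D)$, then
$$\left|\frac{S_0(\ell)}\ell+\frac43I(0)\right|+\left|\frac{S_\parallel(\ell)}\ell+\frac45I(0)\right|\le C_\psi\mathcal R,$$
where
$$\mathcal R=\sup_{|h|\le\ell}|I(h)-I(0)|+\frac\nu\ell\big(\E\|\theta\|^2\,\E\|\nabla\theta\|^2\big)^{1/2}.$$
\end{lemma}
\begin{proof}
Write $n=(n',n_3)$, so that $\delta_{\ell n}u$ depends only on $n'$. In the structure functions, the terms odd in $n_3$ integrate to zero. The terms cubic in $v$ have mean zero because $v$ is a centered Gaussian field. With $J(h)=\E\int\psi|\delta_h\theta|^2\delta_hv\,dx$ we are left with
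\begin{equation}\label{SJ}
S_0(\ell)=\fint_{S^2}n'\cdot J(\ell n')\,dS,\qquad S_\parallel(\ell)=3\fint_{S^2}n_3^2\,n'\cdot J(\ell n')\,dS.
\end{equation}
Let $\Theta(x,h)=\theta(x)\theta(x+h)$ and $\Gamma_\varphi(h)=\E\int\varphi\Theta\,dx$. In both geometries $v(x')\cdot\nabla\psi(x)=0$ for all $x,x'$. It follows that $\E\int\psi(\theta^2+T_h\theta^2)\delta_hv\,dx$ is divergence free in $h$; for the second term, first change variables from $x$ to $x-h$. Therefore
$$\Div_hJ=-2\,\E\int\psi\,\delta_hv\cdot\nabla_h\Theta\,dx.$$
On the other hand,
$$\partial_t\Theta+v\cdot\nabla_x\Theta+\delta_hv\cdot\nabla_h\Theta=\nu(\Delta_x-2\nabla_x\cdot\nabla_h+2\Delta_h)\Theta+f\,T_h\theta+\theta\,T_hf.$$
Integrating against $\psi$ and using stationarity, we obtain
$$\Div_h\big(J+4\nu\Gamma_{\nabla\psi}+4\nu\nabla_h\Gamma_\psi\big)=-4I-2\nu\Gamma_{\Delta\psi}.$$
The vector field and the right side are continuous in $h$. By the Cauchy-Schwarz and Poincar\'e inequalities, $\Gamma_{\nabla\psi}$, $\nabla_h\Gamma_\psi$ and $\Gamma_{\Delta\psi}$ are bounded by $C_\psi(\E\|\theta\|^2\E\|\nabla\theta\|^2)^{1/2}$. The divergence theorem on the disc of radius $r\le\ell$ now gives
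$$\fint_{S^1}e\cdot J(re)\,de=-2rI(0)+O(\ell\mathcal R).$$
Insert this in \eqref{SJ} with $r=\ell|n'|$, and use $\fint_{S^2}|n'|^2=\frac23$ and $\fint_{S^2}n_3^2|n'|^2=\frac2{15}$.
\end{proof}

\section{Proof of the Mixing Estimate}
This section proves the main estimate of the paper.

\begin{prop}\label{mix}
Under Assumptions \ref{a1}--\ref{a3} there are $C,\gamma>0$ such that
$$\E\|\Pi_NU^\nu_{0,t}f_0\|^2\le CNe^{-\gamma t}\qquad\text{for all }\nu\in(0,1],\ N\ge1,\ t\ge0.$$
\end{prop}

Scalar functions on $\T^2$ are complex valued in this section, and $e_m=e^{im\cdot x}$. We give the group of smooth diffeomorphisms of $\T^2$ the $C^\infty$ topology. It acts unitarily on $L^2$ by
$$U_\Phi g=(g\circ\Phi^{-1})\,|\det D\Phi^{-1}|^{1/2}.$$
A \emph{control} is an element $a\in L^1=L^1(0,1;\V)$. Its time-one flow map $\Phi[a]$ preserves area. By Gronwall's inequality, $a\mapsto\Phi[a]$ is Lipschitz from bounded subsets of $L^1$ into every $C^m$. We write $U^\nu[a]$ for the time-one solution operator of $\partial_tg+a\cdot\nabla g=\nu\Delta g$, so that $U^0[a]=U_{\Phi[a]}$. Let $\mathcal X$ be the closure in $L^1$ of $\mathsf r(\partial_t)C_c^\infty((0,1);\V)$.

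Fix $k\in\mathbb Z^2$ with $|k|^2=\lambda$. By a \emph{shear} we mean the time-one map of one of the fields $sk^\perp\sin(k\cdot x+\alpha)$ or $sk\sin(k^\perp\cdot x+\alpha)$, with $s,\alpha\in\R$. These fields belong to $\V$. Let $P_1,P_2$ be the Fourier multipliers with symbols
$$p_1(m)=\frac{(m\cdot k^\perp)^2}{\lambda|m|^2},\qquad p_2(m)=\frac{(m\cdot k)^2}{\lambda|m|^2},\qquad p_j(0)=0.$$
Then $P_1+P_2=\mathrm{Id}$ on $L^2_0$. The plan is to show that the noise can make either $P_j$ small on average. A covariance that does not contract would be insensitive to the noise, and would have to make both small at once.

\begin{lemma}\label{Lcont}
The map $\Phi\mapsto U_\Phi^*P_jU_\Phi$ is continuous in the operator norm.
\end{lemma}
\begin{proof}
For a smooth vector field $w$, let $D_w=w\cdot\nabla+\frac12\Div w$, a skew-symmetric operator. We have
$$[D_w,P_j]e_m=\sum_li\,\hat w_l\cdot(m+l/2)\,\big(p_j(m)-p_j(m+l)\big)\,e_{m+l}.$$
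Here $|m+l/2|\,|p_j(m)-p_j(m+l)|\le C|l|$. This is clear if $|m|\le2|l|$, and otherwise it follows from $|\nabla p_j(\xi)|\le C/|\xi|$. Hence $\|[D_w,P_j]\|\le C\sum|l||\hat w_l|\le C\|w\|_{C^3}$.

A diffeomorphism near $\Phi$ has the form $(\mathrm{id}+b)\circ\Phi$ with $b$ small. The maps $\Psi_\tau=\mathrm{id}+\tau b$ form the flow of $w_\tau=b\circ\Psi_\tau^{-1}$, so on smooth functions
$$\partial_\tau\big(U_{\Psi_\tau}^*P_jU_{\Psi_\tau}\big)=U_{\Psi_\tau}^*[D_{w_\tau},P_j]U_{\Psi_\tau}.$$
Thus $\|U_{\Psi_1}^*P_jU_{\Psi_1}-P_j\|\le C\sup_\tau\|w_\tau\|_{C^3}$, which tends to zero with $b$.
\end{proof}

\begin{lemma}\label{Lshear}
There are shears $\Psi_{j,i}$, with $j=1,2$ and $1\le i\le M$, such that
$$\Big\|\frac1M\sum_{i=1}^MU_{\Psi_{j,i}}^*P_jU_{\Psi_{j,i}}\Big\|\le\frac15,\qquad j=1,2.$$
\end{lemma}
\begin{proof}
We treat $j=1$; for $j=2$ exchange $k$ and $k^\perp$. Let $U_\alpha$ correspond to the shear $x\mapsto x+sk^\perp\sin(k\cdot x+\alpha)$, where $s>0$. Conjugation by a translation shifts $\alpha$. Hence $\fint_0^{2\pi}U_\alpha^*P_1U_\alpha\,d\alpha$ is a Fourier multiplier, and its symbol is $\fint\|P_1^{1/2}U_\alpha e_m\|^2d\alpha$. We have
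$$U_\alpha e_m=e^{i\varphi},\qquad\varphi=m\cdot x-sn\sin(k\cdot x+\alpha),\qquad n=m\cdot k^\perp\in\mathbb Z.$$
If $g$ is $e_m$ times a function of $k\cdot x$, then all its wavenumbers $m'$ satisfy $m'\cdot k^\perp=n$. So the symbol vanishes when $n=0$. For $n\neq0$, such a function satisfies $\|P_1^{1/2}\partial g\|\le|n|\|g\|$, where $\partial=k\cdot\nabla$.

Now $\partial\varphi=-sn\lambda z$, where $z=\cos(k\cdot x+\alpha)-z_0$ for a constant $z_0$. For $\delta\in(0,1)$ put $\zeta=z/(z^2+\delta^2)$. Then
$$e^{i\varphi}=\frac{\delta^2}{z^2+\delta^2}e^{i\varphi}+\frac{i}{sn\lambda}\Big(\partial(\zeta e^{i\varphi})-(\partial\zeta)e^{i\varphi}\Big).$$
The set $\{|z|\le\sqrt\delta\}$ has measure at most $C\delta^{1/4}$, uniformly in $z_0$, and the first term is at most $\delta$ outside it. Also $|\zeta|\le\delta^{-1}$ and $|\partial\zeta|\le\lambda\delta^{-2}$. Consequently
$$\|P_1^{1/2}e^{i\varphi}\|\le C\delta^{1/8}+\frac{2}{s\delta^2},$$
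uniformly in $m$ and $\alpha$. Choosing first $\delta$ and then $s$, we make the norm of the multiplier at most $1/10$. By Lemma \ref{Lcont}, the Riemann sums of the integral in $\alpha$ converge in norm.
\end{proof}

\begin{lemma}\label{Lcontrol}
For every control $a$ and every shear $\Psi$, the map $\Psi\circ\Phi[a]$ lies in the closure of $\{\Phi[a+\chi]:\chi\in\mathcal X\}$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the closure of $\{\Phi[b]:\int_0^1b\,dt=0\}$. Controls can be concatenated and reversed, so $\mathcal H$ is a group. We first show that it contains all shears.

The velocities $c'(0)$ of smooth curves $c(t)$ in $\mathcal H$ with $c(0)=\mathrm{id}$ form a vector space. By the convergence of Euler's method, $c(t/n)^n$ tends to the flow $e^{tc'(0)}$ in $C^\infty$. Hence $\mathcal H$ contains the flow of every field in the $C^\infty$ closure $\mathfrak h$ of this vector space. Let
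$$w=\nabla^\perp\phi,\qquad\phi=-\cos(k\cdot x+\alpha),\qquad\Lambda_\tau(x)=x+k\sin(k^\perp\cdot x+\tau).$$
The commutators $\Lambda_\tau^{-1}e^{tw}\Lambda_\tau e^{-tw}$ come from controls of integral zero. Since $\Lambda_\tau$ preserves area, their velocity at $t=0$ is $\nabla^\perp(\phi\circ\Lambda_\tau-\phi)$. Averaging over $\tau$ gives
$$\Big(\fint_0^{2\pi}\cos(\lambda\sin\tau)\,d\tau-1\Big)w\in\mathfrak h.$$
The coefficient is not zero, so $w=k^\perp\sin(k\cdot x+\alpha)\in\mathfrak h$. The other family of shears is treated in the same way.

It remains to approximate $\Phi[b]\circ\Phi[a]$ when $\int b=0$. Let $a_\tau$ equal $a$ on $(0,1-\tau)$ and $\tau^{-1}b((t-1+\tau)/\tau)$ on $(1-\tau,1)$. These controls are bounded in $L^1$, and $\Phi[a_\tau]\to\Phi[b]\circ\Phi[a]$ as $\tau\to0$. By the Hahn-Banach theorem, $\mathcal X$ is the annihilator of the solutions of $\mathsf r(-\partial_t)y=0$, which form a finite dimensional space of smooth functions on $[0,1]$. Since $\int b=0$, we have $\int\langle a_\tau-a,y\rangle\,dt\to0$ for each such $y$. Therefore $\operatorname{dist}_{L^1}(a_\tau-a,\mathcal X)\to0$, and the Lipschitz property of $\Phi$ finishes the proof.
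\end{proof}

The next lemma is what makes our estimates uniform in $\nu$.

\begin{lemma}\label{Ldiff}
Let $V=U^\nu[a]$ and $U=U^0[a]$. For every Hilbert-Schmidt operator $\rho$ on $L_0^2$,
$$\|V\rho V^*-U\rho U^*\|_\HS^2\le C\big(\|\rho\|_\HS^2-\|V\rho V^*\|^2_\HS\big),$$
where $C$ depends only on a bound for $\|a\|_{L^1}$.
\end{lemma}
\begin{proof}
Let $g_t$ solve the advection-diffusion equation with datum $g$, and put
$$\mathcal D=\|g\|^2-\|g_1\|^2=2\nu\int_0^1\|\nabla g_t\|^2dt,\qquad\Lambda=\exp\int_0^1\|\nabla a\|_{L^\infty}dt.$$
Let $\zeta_t$ solve the transport equation with $\zeta_1=g_1$. The $H^1$ estimates for the two equations give $\|\nabla\zeta_t\|\le\Lambda\|\nabla g_1\|\le\Lambda^2\|\nabla g_t\|$. Since $\frac d{dt}\langle g_t,\zeta_t\rangle=-\nu\langle\nabla g_t,\nabla\zeta_t\rangle$, we get $|\langle g_1-Ug,g_1\rangle|\le\Lambda^2\mathcal D/2$. Hence
$$\|Vg-Ug\|^2=\mathcal D+2\operatorname{Re}\langle g_1-Ug,g_1\rangle\le(1+\Lambda^2)\big(\|g\|^2-\|Vg\|^2\big).$$
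Summing over an orthonormal basis, we obtain the same inequality in the Hilbert-Schmidt norm, with $\rho$ or $\rho^*$ in place of $g$. To conclude, note that
$$\|V\rho V^*-U\rho U^*\|_\HS\le\|(V-U)\rho\|_\HS+\|(V-U)\rho^*\|_\HS,$$
and that $\|V\rho\|_\HS$ and $\|V\rho^*\|_\HS$ are both at least $\|V\rho V^*\|_\HS$.
\end{proof}

Choose $\eta_1,\eta_2,\ldots\in C_c^\infty((0,1);\V)$ such that the functions $\mathsf r(\partial_t)\eta_l$ span a dense subspace of $\mathcal X$. Let $y_l$ be given by Lemma \ref{Lresp}(i). After rescaling the $\eta_l$, we may assume that $\sum\|\eta_l\|_{C^m}<\infty$ and that $\sum\|y_l\|_{L^2}^2\le1$ for all $\nu\in(0,1]$. With independent standard Gaussians $\xi_l$, set
$$\chi=\sum_l\xi_l\,\mathsf r(\partial_t)\eta_l,\qquad\mathcal K^\nu_a\rho=\E\big(U^\nu[a+\chi]\,\rho\,U^\nu[a+\chi]^*\big).$$
The law of $\chi$ does not depend on $\nu$, and its support in $L^1$ is $\mathcal X$.

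\begin{lemma}\label{Lgap}
For each $R$ there is $\kappa_R<1$ such that $\|\mathcal K^\nu_a\rho\|_\HS\le\kappa_R\|\rho\|_\HS$ whenever $\|a\|_{H^1(0,1;\V)}\le R$, $\nu\in(0,1]$, and $\rho$ is a Hilbert-Schmidt operator on $L^2_0$.
\end{lemma}
\begin{proof}
Balls of $H^1$ are compact in $L^1$. It therefore suffices to prove a uniform bound for $a$ in an $L^1$ neighborhood of a given control $a_0$. By Lemmas \ref{Lcont}--\ref{Lcontrol} there are $\chi_{j,i}\in\mathcal X$ and $r>0$ such that
\begin{equation}\label{small}
\Big\|\frac1M\sum_iU^0[a_{j,i}]^*P_jU^0[a_{j,i}]\Big\|\le\frac14\qquad\text{whenever all }\|a_{j,i}-a_0-\chi_{j,i}\|_{L^1}\le2r.
\end{equation}
Each of the events $\{\|\chi-\chi_{j,i}\|_{L^1}\le r\}$ has probability at least some $p_0>0$.

Let $\|a-a_0\|_{L^1}\le r$ and $\|\rho\|_\HS=1$. Put $\sigma=\mathcal K_a^\nu\rho$ and $\delta=1-\|\sigma\|_\HS^2$. With $V=U^\nu[a+\chi]$, the variance identity reads
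$$\E\Big(\|V\rho V^*-\sigma\|_\HS^2+\big(1-\|V\rho V^*\|_\HS^2\big)\Big)=\delta.$$
Both terms are nonnegative. So each of the above events contains a sample of $\chi$ for which both terms are at most $\delta/p_0$. Let $a_{j,i}$ be the corresponding value of $a+\chi$, and let $U_{j,i}=U^0[a_{j,i}]$. By Lemma \ref{Ldiff},
$$\|U_{j,i}\rho U_{j,i}^*-\sigma\|_\HS\le C\sqrt\delta,$$
where $C$ depends only on $a_0$. It follows that
$$\langle P_j\sigma,\sigma\rangle_\HS\le\langle U_{j,i}^*P_jU_{j,i}\rho,\rho\rangle_\HS+2C\sqrt\delta.$$
Average over $i$, use \eqref{small}, and add the cases $j=1,2$. Since $P_1+P_2=\mathrm{Id}$, we get
$$1-\delta\le\tfrac12+4C\sqrt\delta.$$
Thus $\delta$ is bounded below independently of $a$, $\nu$ and $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mix}]
The statement depends only on the law of the noise, so we may realize the noise as we like. Let $y_{l,n}=y_l(\cdot-n)$ for $n\in\mathbb Z$. The operator $\mathcal C=\sum_{l,n}y_{l,n}\otimes y_{l,n}$ on $L^2(\R;\R^d)$ satisfies $0\le\mathcal C\le\mathrm{Id}$. If $\dot\beta'$ is a white noise and $\xi_{l,n}$ are independent standard Gaussians, independent of $\dot\beta'$, then
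$$\dot\beta=(\mathrm{Id}-\mathcal C)^{1/2}\dot\beta'+\sum_{l,n}\xi_{l,n}y_{l,n}$$
is again a white noise. Let $\mathcal G$ be the $\sigma$-algebra generated by $\dot\beta'$. By Lemma \ref{Lresp}(i), $f_0$ is $\mathcal G$-measurable and
$$v(n+\cdot)=a_n+\chi_n\quad\text{on }[0,1],$$
where $a_n=\E(v(n+\cdot)\,|\,\mathcal G)$ and the $\chi_n$ are copies of $\chi$, independent of each other and of $\mathcal G$.

Let $\rho_t$ be the conditional expectation, given $\mathcal G$, of the rank one operator $U^\nu_{0,t}f_0\otimes U^\nu_{0,t}f_0$. By independence, $\rho_{n+1}=\mathcal K^\nu_{a_n}\rho_n$, and $\|\rho_t\|_\HS\le\|\rho_n\|_\HS$ for $n=\lfloor t\rfloor$. Also $\|\rho_0\|_\HS=\|f_0\|^2$.

Let $\mathcal B_n$ be the event that $\|a_i\|_{H^1}>R$ for at least half of the indices $0\le i<n$. By \eqref{expm} and the inequalities of Jensen and Markov,
$$\mathbf P(\mathcal B_n)\le e^{Cn-cR^2n/2}\le e^{-2n}$$
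for a suitable fixed $R$. Outside $\mathcal B_n$, Lemma \ref{Lgap} gives $\|\rho_n\|_\HS\le\kappa_R^{n/2}\|f_0\|^2$. Since $\|\Pi_N\|_\HS\le CN$ on $L^2(\T^2)$, we conclude that
$$\E\|\Pi_NU^\nu_{0,t}f_0\|^2=\E\operatorname{tr}(\Pi_N\rho_t)\le CN\Big(\kappa_R^{n/2}\,\E\|f_0\|^2+e^{-n}\big(\E\|f_0\|^4\big)^{1/2}\Big).$$
This is the claimed bound.
\end{proof}

\section{Proof of the Logarithmic Zeroth Law}
\begin{proof}[Proof of Theorem \ref{T1}]
Whether or not Assumption \ref{a3} holds,
$$\nu\E\|v^\nu\|^2=\frac1{2\pi}\int_\R\frac{\nu\operatorname{tr}\Sigma_h(\omega)}{\omega^2+\nu^2\lambda^2}\,d\omega\longrightarrow\frac{\operatorname{tr}\Sigma_h(0)}{2\lambda}.$$
So Assumption \ref{a3} is necessary for \eqref{WAD}, and we assume it from now on. Then $\E\|\nabla v\|^2=\lambda\E\|v\|^2\le C$ by Lemma \ref{Lv}, and only $\theta$ needs to be considered.

\emph{Step 1: convergence of the dissipation.} The force has finitely many modes, so Proposition \ref{mix} and stationarity give
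\begin{equation}\label{corr}
\big|\E\langle U^\nu_{s,t}f_s,f_t\rangle\big|\le Ce^{-\gamma(t-s)/2}.
\end{equation}
By \eqref{bal}, \eqref{conv} and dominated convergence,
$$\nu\E\|\nabla\theta\|^2=\int_0^\infty\E\langle U^\nu_{0,t}f_0,f_t\rangle\,dt\longrightarrow\int_0^\infty\E\langle U^0_{0,t}f_0,f_t\rangle\,dt=:\ep.$$
The left side is bounded uniformly for $\nu\in(0,1]$.

\emph{Step 2: upper bounds.} Split $\theta_T$ according to the time of injection. For the recent part, the energy inequality and \eqref{corr} give
$$\E\Big\|\int_0^TU^\nu_{s,T}f_s\,ds\Big\|^2\le2\int_0^T\!\!\int_0^t\E\langle U^\nu_{s,t}f_s,f_t\rangle\,ds\,dt\le CT.$$
For the rest, Proposition \ref{mix} and Minkowski's inequality give
$$\E\Big\|\Pi_N\int_{-\infty}^0U^\nu_{s,T}f_s\,ds\Big\|^2\le CNe^{-\gamma T}.$$
Taking $T=\gamma^{-1}\log N$, we obtain
\begin{equation}\label{up}
\E\|\Pi_N\theta\|^2\le C(1+\log N)\qquad\text{for all }N\ge1,\ \nu\in(0,1].
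\end{equation}
For $N=\nu^{-1/2}$, the remaining modes carry energy at most $\nu\E\|\nabla\theta\|^2\le C$. Thus $\E\|\theta\|^2\le C(1+\log(1/\nu))$. This proves \eqref{WAD} and the upper bounds in \eqref{spec} and \eqref{en}.

\emph{Step 3: an independent part of the source.} Let $\eta\in C_c^\infty(0,1)$, let $y$ be given by Lemma \ref{Lresp}(ii), and put $g=\mathsf q(\partial_t)\eta$. For a control $a$, let $\Xi(a)$ be the value at time $1$ of the solution of $\partial_t\zeta+a\cdot\nabla\zeta=g$ with $\zeta(0)=0$. The map $\Xi$ is continuous from $L^1$ to $L^2$. We claim that $\eta$ can be chosen so that
\begin{equation}\label{Xi}
\mathbf P\big(\Xi(v^0)\ne0\big)>0.
\end{equation}
The spectral density $\Sigma_h(\omega)/\omega^2$ of $v^0$ is rational, and it is invertible for all but finitely many $\omega$. Hence no nonzero functional on $L^1$ annihilates $v^0|_{(0,1)}$ almost surely, and this Gaussian vector has full support. So it is enough to find one control with $\Xi\ne0$.

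Write $\mathsf q(s)=\sum_jq_js^j$. For a constant control $w\in\V$, with $D_w=w\cdot\nabla$, integration by parts gives
$$\Xi(w)=\int_0^1\eta(s)\,e^{-(1-s)D_w}\sum_j(-D_w)^jq_j\,ds.$$
Suppose that the sum vanishes for every $w$. Scaling $w$ shows that $D_w^jq_j=0$ for each $j$. By skew-symmetry this implies $w\cdot\nabla q_j=0$. The values of the fields in $\V$ span $\R^2$ at every point, so each $q_j$ is constant, and hence zero. This contradicts $\mathsf q\ne0$. The sum is therefore nonzero for some $w$, and a bump $\eta\ge0$ with small support gives $\Xi(w)\neq0$. This proves \eqref{Xi}. We normalize $\eta$ so that $\|y\|_{L^2}=1$.

The variables $\xi_n=\int y(t-n)\cdot d\beta_t$, $n\in\mathbb Z$, are independent standard Gaussians. Their covariance with $(v,f)$ is the response to $y(\cdot-n)$. They are thus independent of the pair $(v,f')$, where $f'=f-\sum_n\xi_ng(\cdot-n)$. Accordingly,
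$$\theta_t=\theta'_t+\sum_n\xi_n\vartheta^n_t,\qquad\vartheta_t^n=\int_{-\infty}^tU^\nu_{s,t}\,g(s-n)\,ds,$$
where $\theta'$ and the $\vartheta^n$ are functions of $(v,f')$.

Let $\mathcal Q(\theta)$ be either $\nu\|\nabla\theta\|^2$ or $\|\Pi_N\theta\|^2$. Conditioning on $(v,f')$, we get $\E\mathcal Q(\theta_t)\ge\sum_n\E\mathcal Q(\vartheta_t^n)$. Write $\vartheta=\vartheta^0$. Since $\vartheta^n_t$ has the law of $\vartheta_{t-n}$, integration over $t\in[0,1]$ yields
\begin{equation}\label{low}
\E\mathcal Q(\theta)\ge\int_1^\infty\E\mathcal Q(\vartheta_t)\,dt.
\end{equation}
For $t\ge1$ the function $\vartheta$ solves the unforced equation. By \eqref{conv}, $\vartheta_1\to\Xi(v^0)$ in $L^2(\Omega;L^2)$ as $\nu\to0$.

\emph{Step 4: lower bounds.} With the first choice of $\mathcal Q$, the right side of \eqref{low} equals $\frac12\E\|\vartheta_1\|^2$. Hence $\ep\ge\frac12\E\|\Xi(v^0)\|^2>0$, which completes the proof of \eqref{diss}.

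By \eqref{Xi} there are $c_0,p_0>0$ such that $\mathbf P(\|\vartheta_1\|^2\ge2c_0)\ge2p_0$ for all small $\nu$. By Markov's inequality there is $\Lambda$ such that, for each $t\geq1$,
$$\mathbf P\Big(\int_0^t\|\nabla v\|_{L^\infty}ds>\Lambda t\Big)\le p_0.$$
So with probability at least $p_0$ we have both $\|\vartheta_1\|^2\ge2c_0$ and $\sup_{s\le t}\|\nabla\vartheta_s\|\le Ce^{\Lambda t}$. On this event,
$$\|\Pi_N\vartheta_t\|^2\ge2c_0-C(\nu t+N^{-2})e^{2\Lambda t}.$$
If $N_0$ is large, $N_0\le N\le\nu^{-1/2}$ and $1\le t\le(\log N)/(2\Lambda)$, then the right side is at least $c_0$. Now \eqref{low} gives the lower bound in \eqref{spec}. Taking $N=\nu^{-1/2}$ gives the lower bound in \eqref{en}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{IL}]
For each $N$, Proposition \ref{mix}, \eqref{conv} and dominated convergence show that
$$\Pi_N\theta^\nu_t\to\int_{-\infty}^t\Pi_NU^0_{s,t}f_s\,ds\qquad\text{in }L^2(\Omega;L^2).$$
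Summing \eqref{up} over dyadic shells gives $\E\|(1-\Pi_N)\theta^\nu\|^2_{H^{-\sigma}}\le C_\sigma N^{-2\sigma}(1+\log N)$. Hence $\theta^\nu_t$ converges in $L^2(\Omega;H^{-\sigma})$, uniformly in $t$ by stationarity. Since $v^\nu_t\to v^0_t$ in $L^2(\Omega;C^m)$ for every $m$, we can pass to the limit in the weak form of the equations and in $\E\langle u^\nu,Z\rangle$.
\end{proof}

\section{Proof of the 4/3 and 4/5 Laws}
\begin{proof}[Proof of Theorem \ref{T2}]
If the law of $Z$ is translation invariant, then so is the law of \eqref{sol}, and $\psi$ may be replaced by its mean. So let $\psi\equiv1$. Then
$$I(h)-I(0)=\frac12\E\langle\theta,T_hf+T_{-h}f-2f\rangle.$$
Only finitely many modes of $\theta$ appear here, so \eqref{up} gives $|I(h)-I(0)|\le C|h|^2$. By \eqref{bal} and Lemma \ref{Lv}, $I(0)=\nu\E\|\nabla u^\nu\|^2+O(\nu)$. Steps 1 and 2 of the previous section give $\nu^2\E\|\theta\|^2\,\E\|\nabla\theta\|^2\le C\nu\log(1/\nu)$. The theorem now follows from Lemma \ref{KHM} and \eqref{diss}.
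\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $v=(a^\nu(t)\sin x_2,0)$ and $f=Y_1c_1+Y_2c_2$, where $c_1=\sin x_1\sin x_2$ and $c_2=\cos x_1\sin x_2$. The processes $Y_1,Y_2$ are independent of $v$ and have covariance $\frac12e^{-|t|}$. The law of $u^\nu$ is invariant under translations in $x_1$ and $x_3$, so we may assume that $\psi=\psi(x_2)$.

The limit $a^0$ of $a^\nu$ has transfer function $(1+s)^{-2}$, and hence covariance $\frac14(1+|t|)e^{-|t|}$. Therefore $\int_0^ta^0\,ds$ is a centered Gaussian variable with variance
$$\sigma^2(t)=t-\tfrac32+\tfrac12(3+t)e^{-t}.$$

\emph{Step 1: the energy input.} By independence,
$$\E\big(Y_j(0)\theta_0\big)=\frac12\int_0^\infty e^{-t}\,\E\,U^\nu_{0,t}c_j\,dt,$$
which is bounded in $L^2$ uniformly in $\nu$. Since $I(h)=\frac12\E\langle\theta,T_{-h}(\psi f)+\psi T_hf\rangle$, this and \eqref{bal} give
\begin{equation}\label{chan}
|I(h)-I(0)|\le C_\psi|h|,\qquad\nu\E\|\nabla\theta\|^2\le C.
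\end{equation}
Moreover $\sum_jc_j\,U^0_{0,t}c_j=\sin^2x_2\,\cos\big(\sin x_2\int_0^ta^0ds\big)$. By \eqref{conv}, $I(0)\to\int\psi\,\ep\,dx$ as $\nu\to0$, where
$$\ep(x_2)=\frac{\sin^2x_2}{2}\int_0^\infty\exp\Big(-t-\frac12\sigma^2(t)\sin^2x_2\Big)dt.$$
This function is smooth, and it is positive on $(0,\pi)$.

\emph{Step 2: weak anomalous dissipation.} The real function $\theta$ contains only the Dirichlet eigenfunctions $e^{\pm ix_1}\sin(jx_2)$, $j\ge1$. By \eqref{chan}, those with $j>N$ contribute at most $CN^{-2}$ to $\nu\E\|\theta\|^2$. It is therefore enough to prove that $\nu\E|\langle\theta,\phi\rangle|^2\to0$ for each fixed $\phi=e^{ix_1}\sin(jx_2)$.

The function $\phi_t=\phi\exp\big(i\sin x_2\int_t^Ta^\nu ds\big)$ solves the transport equation and vanishes on the walls. Hence
$$\langle\theta_T,\phi\rangle=\langle\theta_0,\phi_0\rangle+\int_0^T\big(\langle f_t,\phi_t\rangle-\nu\langle\nabla\theta_t,\nabla\phi_t\rangle\big)dt.$$
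By \eqref{chan} and the Cauchy-Schwarz inequality,
$$\sqrt\nu\,\E|\langle\theta,\phi\rangle|\le C\big(\E\|\phi_0\|^2_{H^{-1}}\big)^{1/2}+C_{T,\phi}\sqrt\nu.$$
As $|\alpha|\to\infty$, the functions $\phi\,e^{i\alpha\sin x_2}$ tend to zero weakly in $L^2$, and thus strongly in $H^{-1}$. Let $\nu\to0$ and then $T\to\infty$. Since $\sigma^2(T)\to\infty$, we find that $\sqrt\nu\langle\theta,\phi\rangle\to0$ in $L^1(\Omega)$.

Conditionally on $v$, the field $\theta$ is a centered Gaussian with
$$\E(\|\theta\|^2\,|\,v)\le C\int_0^\infty\!\!\int_0^\infty e^{-\nu(s+s')}e^{-|s-s'|}\,ds\,ds'\le C/\nu.$$
So $\sqrt\nu\langle\theta,\phi\rangle$ is bounded in $L^4(\Omega)$, and it tends to zero in $L^2(\Omega)$. As $\E\|v\|^2\le C$, this proves \eqref{WAD}.

\emph{Step 3: conclusion.} Since $v\cdot\nabla\psi=0$, the local energy identity for $\theta$ gives
$$\nu\E\int\psi|\nabla u^\nu|^2dx=I(0)+\frac\nu2\E\int\theta^2\Delta\psi\,dx+O(\nu)\longrightarrow\int\psi\,\ep\,dx.$$
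Let $\ell_\nu=(\nu\E\|u^\nu\|^2)^{1/4}$. By \eqref{chan}, the remainder in Lemma \ref{KHM} satisfies $\mathcal R\le C_\psi(\ell_I+\ell_\nu)$ for $\ell\in[\ell_\nu,\ell_I]$. Both local laws follow.
\end{proof}

\appendix
\section{Uniqueness among solutions independent of $x_3$}\label{App}
We use the argument of Marchioro \cite{Mar}. Let Assumption \ref{a1} hold with $\lambda=1$. Let $(v,\theta)$ be an $x_3$-independent stationary martingale solution of \eqref{NSE}, with paths in $L^\infty_{loc}L^2\cap L^2_{loc}H^1$ as in \cite{Pap}. Extend it, together with $Z$, to a stationary process on $\R$.

Each path of $v$ solves the two-dimensional Navier-Stokes equations in the energy class, so it is smooth in $x$. Subtract the energy identity from the enstrophy identity. The force drops out because $-\Delta F=F$, and we get
$$\frac d{dt}\big(\|\nabla v\|^2-\|v\|^2\big)=-2\nu\big(\|\Delta v\|^2-\|\nabla v\|^2\big)\le-2\nu\big(\|\nabla v\|^2-\|v\|^2\big).$$
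The nonnegative stationary process $\|\nabla v\|^2-\|v\|^2$ must therefore vanish, which means that $v(t)\in\V$. Consequently, for $s<t$,
$$v_t=e^{-\nu(t-s)}v_s+\int_s^te^{-\nu(t-r)}F_r\,dr,\qquad\theta_t=U^\nu_{s,t}\theta_s+\int_s^tU^\nu_{r,t}f_r\,dr.$$
By stationarity, the first term on each right side tends to zero in probability as $s\to-\infty$. Thus $(v,\theta)$ is the function \eqref{sol} of $Z$. Since the stationary law of $Z$ is unique, so is the law of the solution.

\end{document}
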